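\documentclass{scrartcl}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\title{Tur\'an Number Irregularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem*{repeatgap}{Theorem \ref{thm:gap}}
\newtheorem*{repeattwo}{Theorem \ref{thm:two}}

\theoremstyle{remark}
\newtheorem{claim}{Claim}[theorem]

\newcommand{\family}{\mathcal{F}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\ER}{ER}
\DeclareMathOperator{\val}{val}

\begin{document}
\maketitle

\begin{abstract}
The Tur\'an number $\ex(n,\family)$ of a family $\family$ of graphs is the largest number of edges in an $n$-vertex graph with no subgraph in $\family$. For every $\eps>0$ we find a finite family of bipartite graphs for which $\ex(n,\family)/n^{3/2}$ has upper limit $1/2$ and lower limit in $(0,\eps]$. We also show that two forbidden graphs are enough to prevent convergence. This disproves the conjecture of Erd\H{o}s and Simonovits that $\ex(n,\family)$ is asymptotic to $cn^{\alpha}$ for every finite family containing a bipartite graph.
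\end{abstract}

\section{Introduction}

Given a family $\family$ of graphs, we call a graph \emph{$\family$-free} if none of its subgraphs is isomorphic to a member of $\family$. Writing $|G|$ and $e(G)$ for the numbers of vertices and edges of $G$, the \emph{Tur\'an number} of $\family$ is
\[ \ex(n,\family)=\max\{e(G): |G|=n \text{ and $G$ is $\family$-free}\}. \]

When $\family$ has no bipartite member, the Erd\H{o}s--Stone--Simonovits theorem determines this function asymptotically. The remaining case is much less well understood. Its model result, due to K\H{o}v\'ari, S\'os and Tur\'an \cite{KST54}, Erd\H{o}s, R\'enyi and S\'os \cite{ERS66} and Brown \cite{Bro66}, is
\begin{equation}\label{eq:c4}
\ex(n,C_4)=\left(\tfrac12+o(1)\right)n^{3/2}.
\end{equation}
Erd\H{o}s and Simonovits predicted that a formula of this shape always holds, with a rational exponent (see the survey \cite{FS13}). We leave aside the trivial families whose Tur\'an number is bounded.

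\begin{conjecture}[Erd\H{o}s and Simonovits]\label{conj}
For every finite family $\family$ containing a bipartite graph there are constants $\alpha$ and $c>0$ such that $\ex(n,\family)/n^{\alpha}\to c$.
\end{conjecture}

Bukh and Conlon \cite{BC18} showed that every rational in $(1,2)$ is the exponent of some finite family. The analogue of Conjecture \ref{conj} for hypergraphs fails, by the $(6,3)$-theorem of Ruzsa and Szemer\'edi \cite{RS78}. For the hexagon, the lower bound of F\"uredi, Naor and Verstra\"ete \cite{FNV06} uses geometries over fields of characteristic two and applies only to a sparse sequence of $n$. This suggests that convergence might fail, but we know of no earlier graph or finite family for which it has been shown to.

For saturation numbers such failures are known. Extending an example of Pikhurko \cite{Pik04}, Behague \cite{Beh18} found finite families of $r$-graphs whose normalised saturation number does not converge. Her idea is to forbid every small way of departing from one efficient construction, a union of disjoint cliques of order $k$. That construction needs $k\mid n$, and for other $n$ the forbidden family rules out any efficient substitute.

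We carry this idea over to Tur\'an numbers. The limit in \eqref{eq:c4} exists because there is a projective plane of every prime order, and consecutive primes are close together. We will forbid every small departure from a plane of one fixed characteristic $p$. A dense $\family$-free graph is then forced to carry a group of exponent $p$ and of order about $\sqrt n$. The order of such a group is a power of $p$, and this takes the place of the condition $k\mid n$.

\begin{repeatgap}
For every $\eps>0$ there is a finite family $\family$ of bipartite graphs such that
\[ 0<\liminf_{n\to\infty}\frac{\ex(n,\family)}{n^{3/2}}\le\eps
\qquad\text{and}\qquad
\limsup_{n\to\infty}\frac{\ex(n,\family)}{n^{3/2}}=\frac12 . \]
In particular, Conjecture \ref{conj} is false.
\end{repeatgap}

Section \ref{sec:gap} contains the proof. It uses compactness, and so gives no bound on the size of $\family$. In Section \ref{sec:two} we give an independent and elementary argument for an explicit family of two graphs. The gap it provides is small, but it identifies exactly when the bound \eqref{eq:c4} is approached.

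\begin{repeattwo}
There is a connected bipartite graph $H$ on $15$ vertices such that $\family=\{C_4,H\}$ satisfies $\ex(n,\family)=\Theta(n^{3/2})$ and the following holds. Along any sequence of values of $n$ tending to infinity, $\ex(n,\family)/n^{3/2}$ tends to $1/2$ if and only if the distance from $\log_4 n$ to the nearest integer tends to $0$.
\end{repeattwo}

Several ingredients are borrowed. Theorem \ref{thm:gap} uses dependent random choice as in the Balog--Szemer\'edi--Gowers theorem \cite{Gow98}, a count of popular differences as in Tao \cite{Tao08}, Ruzsa's covering argument \cite{Ruz99}, and Fourier regularity in the style of Green \cite{Gre05}. The ultraproduct viewpoint follows Hrushovski \cite{Hru12}, and the recovery of group structure from a dense partial Latin square was studied by Gowers and Long \cite{GL20}. Theorem \ref{thm:two} is a robust form of the classical fact that the Fano configuration forces an elementary abelian $2$-group (see \cite{Gle56,HW81}), proved by self-correction as in \cite{BLR93}. As we recall it, configurations that depend on the characteristic also appear in the counterexample to the compactness conjecture announced by OpenAI in 2026; we use nothing from that work. Apart from \eqref{eq:c4} and standard facts about polarity graphs and ultraproducts, everything we need is proved below.

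We do not settle the case of a single forbidden graph. This and other questions are discussed in Section \ref{sec:problems}.

\section{A Proof That the Gap Can Be Arbitrarily Large}
\label{sec:gap}

For a field $\F$, the \emph{polarity graph} $\ER(\F)$ has the one-dimensional subspaces of $\F^3$ as its vertices, two distinct subspaces being adjacent if they are orthogonal. It is $C_4$-free, and $\ER(\F_q)$ has $q^2+q+1$ vertices and $q(q+1)^2/2$ edges \cite{ERS66,Bro66}.

Suppose that a bipartite graph, whose two sides we call \emph{points} and \emph{lines}, is a subgraph of $\ER(\F)$. Replacing each line by its orthogonal complement gives distinct points and distinct lines of the projective plane over $\F$, with adjacent vertices incident. Let $x,y,z$ be three points on a line $\ell$. We can choose affine coordinates $(X,Y)$ off $\ell$ so that the other lines through $x$, $y$ and $z$ are those on which $X$, $Y$ and $X+Y$, respectively, are constant. We call this constant the \emph{value} of the line, and denote it by the same letter as the line. Distinct lines through the same one of $x,y,z$ have distinct values. If lines $r,c,s\ne\ell$ through $x,y,z$ have a common point, then this point is $(r,c)$ and
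\begin{equation}\label{eq:add}
r+c=s.
\end{equation}

A \emph{partial Latin square} consists of sets $R,C,S$ of \emph{rows}, \emph{columns} and \emph{symbols}, together with a set of \emph{cells} $(r,c,s)\in R\times C\times S$, any two of which agree in at most one coordinate. A \emph{link} from a symbol $a$ to a symbol $a'$ is a sequence of cells, not necessarily distinct, of the form
\[ (r_1,c,a),\quad (r_2,c,s),\quad (r_3,c',s),\quad (r_4,c',a'). \]
Its \emph{word} is $(r_1,r_2,r_3,r_4)$. A link is determined by its word together with either one of its ends. If every cell satisfies \eqref{eq:add}, then
\begin{equation}\label{eq:link}
a-a'=r_1-r_2+r_3-r_4 .
\end{equation}

\begin{theorem}\label{thm:gap}
For every $\eps>0$ there is a finite family $\family$ of bipartite graphs such that
\[ 0<\liminf_{n\to\infty}\frac{\ex(n,\family)}{n^{3/2}}\le\eps
\qquad\text{and}\qquad
\limsup_{n\to\infty}\frac{\ex(n,\family)}{n^{3/2}}=\frac12 . \]
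In particular, Conjecture \ref{conj} is false.
\end{theorem}

\begin{proof}
We may assume that $\eps<1$. For a prime $p$ and an integer $N\ge4$, let $\family(p,N)$ consist of all bipartite graphs on at most $N$ vertices that are not a subgraph of $\ER(\F_q)$ for any power $q$ of $p$.

This family contains $C_4$, so the upper limit is at most $1/2$. If $q$ is a power of $p$, then $\ER(\F_q)$ is $\family(p,N)$-free. It stays so when isolated vertices are added, as the result is a subgraph of $\ER(\F_{q^j})$ for large $j$. Hence the upper limit is exactly $1/2$, and the lower limit is at least $1/(2p^3)$.

We will find a constant $K$, depending only on $\eps$, with the following property.
\begin{itemize}
\item[$(\dagger)$] For every prime $p$ there is an $N$ such that, if $n\ge N$ and $\ex(n,\family(p,N))\ge\eps n^{3/2}$, then some power of $p$ lies in $[\sqrt n/K,\,K\sqrt n]$.
\end{itemize}
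This suffices: for a prime $p>K^2$, it gives $\ex(n,\family(p,N))<\eps n^{3/2}$ whenever $n\ge N$ is an odd power of $p$.

The proof of $(\dagger)$ rests on three claims, which we prove at the end. The first two concern finite objects.

\begin{claim}\label{claim:latin}
For every $\delta>0$ there is a $\theta>0$ with the following property. Suppose that a partial Latin square has $|R|,|C|,|S|\le m$ and at least $\delta m^2$ cells. Then there are $A\subseteq S$, $B\subseteq R$, $r_0\in B$, $c_0\in C$ and a set $P$ of at least $\theta m^2$ cells such that:
\begin{enumerate}[i)]
\item for all $a,a'\in A$ there are at least $\theta m^3$ links from $a$ to $a'$;
\item for all $b\in B$ there are at least $\theta m$ columns in which the rows $b$ and $r_0$ both have a cell with symbol in $A$;
\item every cell $(b,c,s)\in P$ has $b\in B$, and $(b',c_0,s)$ is a cell for some $b'\in B$.
\end{enumerate}
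\end{claim}

\begin{claim}\label{claim:fourier}
For every prime $p$ and all $\rho,\lambda>0$ there is a $t$ with the following property. Let $W$ be a finite vector space over $\F_p$ and let $P\subseteq W$ have $|P|\ge\rho|W|$. Let $L_1,\dots,L_t$ be subspaces with $L_i\cap L_j=0$ and $|L_i||L_j|\ge\rho|W|$ for $i\neq j$. Suppose that, for each $i$, some $m$ or fewer cosets of $L_i$ cover at least $\lambda|P|$ points of $P$. Then $|L_j|\le 2m/\lambda$ for some $j$.
\end{claim}

Put $\kappa=\eps/2$, $\beta=\kappa^2/4$ and $\delta=\beta^4\kappa^2/18$, let $\theta$ be given by Claim \ref{claim:latin}, and set
\[ K=\max\left\{\frac{2}{\beta\theta},\ \frac{12}{\beta\kappa}\right\}. \]
None of these constants depends on $p$. Suppose that $(\dagger)$ fails for some prime $p$. Then for every $N\ge 4$ there is an $\family(p,N)$-free graph with $n=n_N\ge N$ vertices and at least $\eps n^{3/2}$ edges, where $[\sqrt n/K,K\sqrt n]$ contains no power of $p$.

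We first find a partial Latin square in each of these graphs, for $N$ large. Take a bipartite subgraph with at least half of the edges, and repeatedly delete vertices of degree less than $\kappa\sqrt n$. This leaves a non-empty bipartite graph $G_N$ of minimum degree at least $\kappa\sqrt n$. Call its sides points and lines. As $G_N$ is $C_4$-free, every vertex $v$ has $\deg(v)(\kappa\sqrt n-1)\le n$, so all degrees are at most $m=\lceil2\sqrt n/\kappa\rceil$.

Fix a line $\ell$ and call its neighbours \emph{directions}. Say that a point which is not a direction \emph{sees} a direction $w$ if it has a common neighbour with $w$. Every direction is seen by at least $(\kappa\sqrt n-1)^2\ge2\beta n$ points. So at least $\beta n$ points each see at least a $\beta$ fraction of the directions. By averaging, there are three distinct directions $x,y,z$ such that at least $\beta^4n/2\ge\delta m^2$ of these points see all three.

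Let $R,C,S$ be the sets of lines other than $\ell$ through $x,y,z$ respectively. Each of the points just found lies on exactly one line of each set, and two points lie on at most one common line. So these points are the cells of a partial Latin square. Take $A,B,r_0,c_0,P$ as in Claim \ref{claim:latin}.

Now take the ultraproduct of all of these objects along a non-principal ultrafilter on the values of $N$. We write $G$ for the ultraproduct of the $G_N$ and keep the other names. As usual, a set or map is \emph{internal} if it is an ultraproduct of sets or maps. Every internal subset of the sets considered here has a size, which is a nonstandard integer, and facts about finite sets transfer to them by \L o\'s's theorem. The word `finite' and the indices $i,j,t$ keep their ordinary meaning.

Every finite subgraph of $G$ is a subgraph of $G_N$ for arbitrarily large $N$, and therefore of $\ER(\F_q)$ for some power $q$ of $p$. By the compactness theorem, $G$ is a subgraph of $\ER(\F)$ for some field $\F$ of characteristic $p$. Fix such an embedding. It gives the rows, columns and symbols values in $\F$ satisfying \eqref{eq:add}. The embedding need not be internal, so we cannot yet count subsets of $\F$. Our third claim deals with this.

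\begin{claim}\label{claim:group}
Let $V$ be the additive subgroup of $\F$ generated by $B-B$. Then $V$ can be identified with an internal group in such a way that the map $B\times B\to V$ given by $(b,b')\mapsto b-b'$ is internal. Moreover $|V|\le Mm$ for some finite $M$.
\end{claim}

Let us see how the claims give a contradiction. Put $W=V\times V$. By (iii), each point $(b,c)$ of $P$ satisfies
\[ (b,c)-(r_0,c_0)=(b-r_0,\ b'-b)\in W . \]
After this translation we may therefore regard $P$ as an internal subset of $W$.

Call a direction \emph{rich} if it is seen by at least $\beta|P|/2$ points of $P$. Every point of $P$ sees at least a $\beta$ fraction of the directions, so at least a $\beta/2$ fraction of the directions are rich. In particular there are infinitely many.

For a rich direction $w$, let $D_w\subseteq W$ be the set of differences of two points of $P$ lying on a common line through $w$. This set is internal and symmetric, and contains $0$. There are at most $m$ lines through $w$, so
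\[ |D_w|\ge\frac{\beta|P|}{2m}\ge\frac{\beta\theta m}{2}. \]
Also $D_w$ lies in the one-dimensional subspace $\Lambda_w$ of $\F^2$ with direction $w$. One of the two coordinate projections is injective on $\Lambda_w$. Hence the $i$-fold sumset $iD_w$ has size at most $|V|\le Mm$ for every $i$.

It follows that the increasing sequence $iD_w$ stabilises. Otherwise we could choose $g_i\in 3iD_w\setminus(3i-1)D_w$ for every $i\geq 1$. The sets $g_1+D_w,\dots,g_j+D_w$ would be disjoint subsets of $(3j+1)D_w$, which is impossible for $j>2M/(\beta\theta)$. So $D_w$ generates an internal subgroup $L_w$ of $W$, and $L_w\subseteq\Lambda_w$. In particular $L_w\cap L_{w'}=0$ for distinct rich directions $w,w'$.

The points of $P$ that see $w$ are covered by at most $m$ cosets of $L_w$. Since $|W|\le M^2m^2$, there is a real $\rho>0$ such that $|P|\ge\rho|W|$ and $|L_w||L_{w'}|\ge\rho|W|$ for all rich $w,w'$. Apply Claim \ref{claim:fourier}, with $\lambda=\beta/2$, to any $t$ rich directions. We obtain a direction $w$ with
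\[ \frac{\sqrt n}{K}\le\frac{\beta\theta m}{2}\le|L_w|\le\frac{4m}{\beta}\le K\sqrt n . \]
Since $L_w$ is an internal group of exponent $p$, it is an ultraproduct of groups whose orders are powers of $p$. So for some $N$ the interval $[\sqrt{n_N}/K,K\sqrt{n_N}]$ contains a power of $p$, which is the desired contradiction.

We now prove the three claims.

\begin{proof}[Proof of Claim \ref{claim:latin}.]
Add unused rows, columns and symbols so that there are exactly $m$ of each. Put $\delta_1=\delta/2$ and discard the cells of every symbol that lies in fewer than $\delta_1m$ cells. At least $\delta_1m^2$ cells remain. Join a symbol to a column if they lie in a common remaining cell. Call an ordered pair of symbols \emph{poor} if they have fewer than $\delta_1^2m/16$ common neighbours.

Let $U$ be the neighbourhood of a uniformly random column, and let $Y$ be the number of poor pairs in $U$. Then $\mathbb E|U|^2\ge\delta_1^2m^2$ and $\mathbb EY\le\delta_1^2m^2/16$. So we can fix $U$ with $|U|^2-8Y\ge\delta_1^2m^2/2$. This gives $|U|\ge\delta_1m/2$ and $Y\le|U|^2/8$.

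Let $A$ consist of the symbols in $U$ that form a poor pair with at most $|U|/4$ members of $U$. Then $|A|\ge|U|/2$. For any $a,a'\in A$, at least $|U|/2$ symbols form a poor pair with neither. Hence there are at least $(\delta_1m/4)(\delta_1^2m/16)^2$ links from $a$ to $a'$, which gives (i).

From now on consider only cells with symbol in $A$. There are at least $\delta_1^2m^2/4$ of them. Put $\delta_2=\delta_1^2/8$ and discard the cells of every row containing fewer than $\delta_2m$ of them. At least $\delta_2m^2$ cells remain, so by the Cauchy--Schwarz inequality at least $\delta_2^2m^3$ ordered pairs of remaining cells share a column. Some row $r_0$ contains the first cell of at least $\delta_2^2m^2$ of these pairs. Let $B$ be the set of rows that have a remaining cell in the same column as $r_0$ at least $\delta_2^2m/2$ times. Then $|B|\ge\delta_2^2m/2$ and $r_0\in B$, and (ii) holds.

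Finally, at least $\delta_3m^2$ remaining cells have their row in $B$, where $\delta_3=\delta_2^3/2$. At least $\delta_3^2m^3$ ordered pairs of these share a symbol. Some column $c_0$ contains the first cell of at least $\delta_3^2m^2$ such pairs. The second cells of these pairs are distinct, and we let $P$ be the set of them. This gives (iii), and we take $\theta$ to be the smallest of the constants obtained.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:fourier}.]
We use the uniform probability measure on $W$. Let $f$ be the indicator function of $P$, so that $\sum_\chi|\hat f(\chi)|^2\le1$. Choose an integer $t_0$ with $\sqrt{2/t_0}\le\lambda\rho/2$, and then $\eta>0$ with $t_0^2\eta^2\le\rho$. Let $Z$ be the group generated by the characters $\chi$ with $|\hat f(\chi)|>\eta$. Then $|Z|\le p^{1/\eta^2}$. Put
\[ e_i=\sum_{\chi\in L_i^\perp\setminus Z}|\hat f(\chi)|^2 . \]

For $i\ne j$ we have $|L_i^\perp\cap L_j^\perp|=|W|/(|L_i||L_j|)\le1/\rho$. Using $k\le1+\binom k2$ for a character lying in $k$ of the annihilators, we see that the sum of any $t_0$ of the $e_i$ is at most $1+t_0^2\eta^2/\rho\le2$. So fewer than $t_0$ indices have $e_i>2/t_0$. The number of subgroups of $Z$ is bounded in terms of $p,\rho,\lambda$. Hence, if $t$ is large, there are $i\ne j$ with $e_i\le2/t_0$ and $L_i^\perp\cap Z=L_j^\perp\cap Z$. Let $U\le W$ be the annihilator of this common group, so that $U$ contains $L_i$ and $L_j$.

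For a subspace $L$, write $f_L$ for the average of $f$ over cosets of $L$. By Parseval's identity, $\|f_{L_i}-f_U\|_2^2=e_i$. Let $h$ be the indicator function of the union of the given cosets of $L_i$. Then $h_U\le m/|U:L_i|$ everywhere, and so
\[ \lambda\,\mathbb Ef\le\langle f,h\rangle=\langle f_{L_i},h\rangle
\le\langle f,h_U\rangle+\sqrt{e_i}\le\frac{m}{|U:L_i|}\,\mathbb Ef+\frac{\lambda\rho}{2}. \]
As $\mathbb Ef\ge\rho$, we get $|U:L_i|\le2m/\lambda$. Since $L_j\cap L_i=0$, the subspace $L_j$ embeds in $U/L_i$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:group}.]
Put $D=B-B\subseteq\F$. For $u=(b_1,\dots,b_{2j})\in B^{2j}$ let
\[ \val(u)=b_1-b_2+\dots+b_{2j-1}-b_{2j}, \]
so that $jD$ is the image of $B^{2j}$ under $\val$. We begin by representing $\val(u)$ in many ways as an alternating sum of $h=8j+4$ rows.

Fix $a_0\in A$. Write $\val(u)$ as the sum of the $2j$ terms $\pm(b_i-r_0)$. For each term, choose one of the columns provided by (ii). By \eqref{eq:add}, this expresses the term as $a_i-a_i'$, where $a_i,a_i'\in A$ are the two symbols in that column, taken in the appropriate order. Thus
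\[ \val(u)=(a_1-a_0)+(a_2-a_1')+\dots+(a_{2j}-a_{2j-1}')+(a_0-a_{2j}'). \]
For each of these $2j+1$ brackets choose a link from its first symbol to its second, and concatenate the words of the links. By \eqref{eq:link}, the result is an element of $R^h$ with alternating sum $\val(u)$. Let $T(u)$ be the set of all elements of $R^h$ obtained in this way. The definition of $T(u)$ refers only to the partial Latin square, so the map $u\mapsto T(u)$ is internal.

Different choices give different elements of $T(u)$. Indeed, $a_0$ and the first word determine the first link, and hence $a_1$. Then $a_1$ determines the first chosen column, and hence $a_1'$, and we continue in the same way. By (i) and (ii),
\begin{equation}\label{eq:T}
|T(u)|\ge(\theta m)^{2j}(\theta m^3)^{2j+1}=\theta^{4j+1}m^{h-1}.
\end{equation}

Next we show that $Z_j=\{u\in B^{2j}:\val(u)=0\}$ is internal. Distinct rows have distinct values, so an element of $R^h$ with alternating sum $0$ is determined by its first $h-1$ entries. Any internal set of such elements therefore has size at most $m^{h-1}$. By \eqref{eq:T}, there is a maximal finite collection $u_1,\dots,u_t\in Z_j$ for which the sets $T(u_i)$ are pairwise disjoint. By maximality, $T(u)$ meets their union whenever $u\in Z_j$. Conversely, if $T(u)$ meets their union then $\val(u)=0$. This describes $Z_j$ internally.

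Equations between sums and differences of the elements $\val(u)$ can be rewritten as membership of some $Z_j$. So each $jD$ may be identified with the quotient of $B^{2j}$ by an internal equivalence relation, and the inclusions, additions and negations between these sets are internal. Different values of $\val(u)$ give disjoint sets $T(u)$, so \eqref{eq:T} also yields
\[ |jD|\le\theta^{-(4j+1)}m . \]

It remains to show that $V=jD$ for some $j$. By (iii) we have $|B|\ge\theta m$. For $\xi\in2D$ the set $\xi+B-r_0$ is a subset of $3D$ of size $|B|$. Hence there is a maximal finite set $\Xi\subseteq2D$ for which these translates are pairwise disjoint. By maximality $2D\subseteq\Xi+D$. Induction now gives $iD\subseteq\langle\Xi\rangle+D$ for every $i$, where $\langle\Xi\rangle$ is the group generated by $\Xi$. As $\F$ has characteristic $p$, we have $\langle\Xi\rangle+D\subseteq jD$ for $j=2(p-1)|\Xi|+1$. Thus $V=jD$, as required.
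\end{proof}

This completes the proof of Theorem \ref{thm:gap}.
\end{proof}

Note that $(\dagger)$ says more than we needed. By taking $p$ large, we can make the upper logarithmic density of the set of $n$ with $\ex(n,\family)\ge\eps n^{3/2}$ as small as we like.

\section{A Forbidden Family of Size Two}
\label{sec:two}

The family in Theorem \ref{thm:gap} is not explicit. If we only want to show that the limit fails to exist, then we may assume that our graph is almost as dense as a polarity graph. In this range, and with $p=2$, one graph besides $C_4$ does the work of the whole family.

Let $H$ be the bipartite graph with points $x,y,z,v_1,v_2,v_3,v_4$ and lines $\ell,r,r',a,b,b',s,t$, in which the points have the following neighbourhoods:
\begin{gather*}
x:\{\ell,r,r'\},\qquad y:\{\ell,a,b,b'\},\qquad z:\{\ell,s,t\},\\
v_1:\{r,a,s\},\qquad v_2:\{r',a,t\},\qquad v_3:\{r',b,s\},\qquad v_4:\{r,b',t\}.
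\end{gather*}
Identifying $b$ with $b'$ turns $H$ into the incidence graph of the Fano plane. So forbidding $H$ asks that the Fano configuration always closes up.

\begin{theorem}\label{thm:two}
There is a connected bipartite graph $H$ on $15$ vertices such that $\family=\{C_4,H\}$ satisfies $\ex(n,\family)=\Theta(n^{3/2})$ and the following holds. Along any sequence of values of $n$ tending to infinity, $\ex(n,\family)/n^{3/2}$ tends to $1/2$ if and only if the distance from $\log_4 n$ to the nearest integer tends to $0$.
\end{theorem}

\begin{proof}
Let $H$ be the graph defined above. In a copy of $H$ in $\ER(\F)$, equation \eqref{eq:add} gives $r+a=r'+b$ and $r'+a=r+b'$, so that $b-b'=2(r-r')$. Since $b\ne b'$, this is impossible in characteristic two. Thus $\ER(\F_q)$ is $\family$-free when $q$ is a power of two.

Adding isolated vertices and using \eqref{eq:c4}, we get $\ex(n,\family)=\Theta(n^{3/2})$. If $n=(1+o(1))q^2$ with $q$ a power of two, then by adding isolated vertices or taking a random induced subgraph we get $\ex(n,\family)=(1/2+o(1))n^{3/2}$.

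For the converse, call a partial Latin square \emph{closed} if
\[ (r,a,s),\ (r',a,t),\ (r',b,s),\ (r,b',t)\text{ are cells}\quad\Longrightarrow\quad b=b' . \]
Call it \emph{$(m,\gamma)$-full} if $1\le|R|,|C|,|S|\le m$ and every row, column and symbol lies in at least $(1-\gamma)m$ cells. The converse follows from two claims.

\begin{claim}\label{claim:full}
Let $\eps>0$ be small, let $n$ be large in terms of $\eps$, and put $\delta=\sqrt{20\eps}$ and $m=\lfloor(1+\delta)\sqrt n\rfloor$. If $\ex(n,\family)\ge(1/2-\eps)n^{3/2}$, then there is a closed $(m,8\sqrt\delta)$-full partial Latin square.
\end{claim}

\begin{claim}\label{claim:power}
If $\gamma\le10^{-4}$ and there is a closed $(m,\gamma)$-full partial Latin square, then some power of two lies between $(1-\gamma)m$ and $(1+2000\gamma)m$.
\end{claim}

Together these show that if $\ex(n,\family)\ge(1/2-\eps)n^{3/2}$ and $n$ is large, then $\sqrt n$ is within a factor $1+O(\eps^{1/4})$ of a power of two. This gives the theorem, so we turn to the claims.

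\begin{proof}[Proof of Claim \ref{claim:full}.]
Let $G$ be $\family$-free with $n$ vertices and $e\ge(1/2-\eps)n^{3/2}$ edges. Let $\pi(v)$ be the number of other vertices that have a common neighbour with $v$. As $G$ is $C_4$-free,
\[ \sum_v\pi(v)=\sum_v\deg(v)(\deg(v)-1)\le n^2 . \]
By convexity this sum is at least $4e^2/n-2e\ge(1-5\eps)n^2$. The upper bound also gives
\begin{equation}\label{eq:var}
\sum_v\left(\deg(v)-\sqrt n\right)^2\le2n^2+2e-4e\sqrt n\le5\eps n^2=\frac{\delta^2n^2}{4}.
\end{equation}

Call $v$ \emph{typical} if $|\deg(v)-\sqrt n|\le\delta\sqrt n$ and $\pi(v)\ge(1-\delta)n$. At most $n/4$ vertices fail the first condition and at most $\delta n/4$ fail the second. So the degrees of the typical vertices sum to more than $2n$, and some vertex $\ell$ has three typical neighbours $x,y,z$. Let $R,C,S$ be the neighbourhoods of $x,y,z$ with $\ell,x,y,z$ removed. These sets have size at most $m$, and they are disjoint because $G$ is $C_4$-free.

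At least $(1-3\delta)n$ vertices have a common neighbour with each of $x,y,z$. Discard those that are equal or adjacent to one of $\ell,x,y,z$. By \eqref{eq:var} we have $\deg(\ell)\le\sqrt n+\delta n/2$, so at least $(1-4\delta)n\ge(1-7\delta)m^2$ vertices remain. Each has exactly one neighbour in each of $R,C,S$, and any two have at most one common neighbour. They are therefore the cells of a partial Latin square.

This square is closed. Indeed, suppose that four cells violate the condition. Then $r\ne r'$, since otherwise $s=t$ and $b=b'$. As distinct cells agree in at most one coordinate, it follows that $s\ne t$, that $a\notin\{b,b'\}$, and that the four cells are distinct. Together with $\ell,x,y,z$ and their rows, columns and symbols, they form a copy of $H$.

Finally, put $\eta=7\delta$ and add unused rows, columns and symbols so that there are $m$ of each. At most $\sqrt\eta\,m$ of each kind lie in fewer than $(1-\sqrt\eta)m$ cells. Delete all of these together with their cells. Each remaining row, column or symbol loses at most $2\sqrt\eta\,m$ cells. Since $3\sqrt\eta\le8\sqrt\delta$, the result is as required.
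\end{proof}

\begin{proof}[Proof of Claim \ref{claim:power}.]
Say that two rows, columns or symbols of different kinds \emph{meet} if they lie in a common cell. Each of them meets at least $(1-\gamma)m$, and misses at most $\gamma m$, of each other kind.

For distinct rows $r,r'$, join two columns $a,b$ if $(r,a,s)$ and $(r',b,s)$ are cells for some $s$. Because the square is closed, the resulting undirected graph is a matching. Let $\sigma_{rr'}=\sigma_{r'r}$ be the involution of $C$ that swaps the matched pairs and fixes the other columns. Let $\sigma_{rr}$ be the identity, and let $\Sigma$ be the set of all these permutations. Then
\begin{equation}\label{eq:sigma}
(r,a,s)\text{ and }(r',b,s)\text{ are cells}\quad\Longrightarrow\quad\sigma_{rr'}(a)=b .
\end{equation}
For permutations $f,g$ of $C$ put $d(f,g)=|\{a:f(a)\ne g(a)\}|/m$. This metric is invariant under multiplication on either side. We will show that, up to small errors in this metric, $\Sigma$ is a group.

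At least $(1-3\gamma)m$ symbols meet any three given rows $r,r',r''$. By \eqref{eq:sigma} this gives
\[ d(\sigma_{r'r''}\sigma_{rr'},\ \sigma_{rr''})\le3\gamma . \]
Exchanging $r$ and $r''$, we see that two members of $\Sigma$ with a row in common commute up to distance $6\gamma$. Any $\sigma_{uu'}$ is within $3\gamma$ of $\sigma_{ru'}\sigma_{ru}$, so it commutes with any $\sigma_{rw}$ up to distance $18\gamma$.

Now let $g$ be a product of two members of $\Sigma$. Call a triple $(a,r,w)\in C\times R\times R$ \emph{bad} if $g\sigma_{rw}(a)\ne\sigma_{rw}g(a)$. There are at most $36\gamma m^3$ bad triples. We draw two conclusions.

\emph{First, for at least $(1-1442\gamma)m$ rows $r$ there is a row $r'$ with $d(g,\sigma_{rr'})\le1/16$.} Choose a column $a$ lying in at most $72\gamma m^2$ bad triples, and put $b=g(a)$. For at least $(1-2\gamma)m$ rows $r$ there are cells $(r,a,s)$ and $(r',b,s)$. For all but $1440\gamma m$ of these rows, at most $m/20$ triples $(a,r,w)$ are bad. Fix such a row $r$, with its $r'$ and $s$.

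For at least $(1-2\gamma)m$ rows $w$ there are cells $(w,a_w,s)$ and $(w,b,t_w)$. The columns $a_w$ are distinct, and so are the symbols $t_w$. Hence for at least $(1-4\gamma)m$ of these rows there are also cells $(r',e,t_w)$ and $(r,e',t_w)$. By \eqref{eq:sigma}, both $e$ and $a_w$ equal $\sigma_{r'w}(b)$. Applying \eqref{eq:sigma} twice more,
\[ \sigma_{rr'}(a_w)=\sigma_{rr'}(e)=e'=\sigma_{rw}(b). \]
If $(a,r,w)$ is not bad, then also $g(a_w)=g\sigma_{rw}(a)=\sigma_{rw}(b)$. So $d(g,\sigma_{rr'})\le4\gamma+1/20\le1/16$.

\emph{Second, if $\sigma,\sigma'\in\Sigma$ and $d(\sigma,\sigma')<1/2$, then $d(\sigma,\sigma')\le1/50$.} Take $g=\sigma\sigma'$. Its set $Z$ of fixed points is the set where $\sigma$ and $\sigma'$ agree, so $|Z|\ge2m/5$. For $a\in Z$ and $b\notin Z$, at least $m/2$ ordered pairs of rows $(r,w)$ satisfy $\sigma_{rw}(a)=b$, and each gives a bad triple $(a,r,w)$. Thus $|Z||C\setminus Z|\le72\gamma m^2$, and $d(\sigma,\sigma')\le180\gamma\le1/50$.

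By the second conclusion, being at distance less than $1/2$ is an equivalence relation on $\Sigma$. Let $\Gamma$ be the set of classes. Define $[\sigma][\sigma']=[\tau]$, where $\tau\in\Sigma$ satisfies $d(\sigma\sigma',\tau)\le1/16$. Such a $\tau$ exists by the first conclusion. Its class does not depend on the choices made, since $2/16+2/50<1/2$. The two bracketings of $[\sigma][\sigma'][\sigma'']$ have representatives within $1/8$ of $\sigma\sigma'\sigma''$, so they are equal. The class of the identity is neutral, and every class is its own inverse. Hence $\Gamma$ is a group in which every element has order at most two, and $|\Gamma|$ is a power of two.

It remains to estimate $|\Gamma|$. For distinct rows $w,w'$, the permutations $\sigma_{rw}$ and $\sigma_{rw'}$ differ on at least $(1-3\gamma)m$ columns, one for each symbol meeting $r$, $w$ and $w'$. So $|\Gamma|\ge|R|\ge(1-\gamma)m$. On the other hand, the first conclusion with $g\in\Sigma$ shows that every class contains $\sigma_{rr'}$ for at least $(1-1442\gamma)m$ of the at most $m^2$ ordered pairs $(r,r')$. So $|\Gamma|\le m/(1-1442\gamma)\le(1+2000\gamma)m$.
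\end{proof}

This completes the proof of Theorem \ref{thm:two}.
\end{proof}

\section{Some Remaining Problems}
\label{sec:problems}

Our results leave open the form of Conjecture \ref{conj} in which only one graph is forbidden. The graph $H$ of Section \ref{sec:two} is a natural test case, although we use the absence of $C_4$ throughout our argument and do not know the order of magnitude of $\ex(n,H)$.

\begin{question}\label{q:single}
Is there a single bipartite graph $F$ with $\ex(n,F)=\Theta(n^{3/2})$ for which $\ex(n,F)/n^{3/2}$ does not converge? Does $H$ have this property?
\end{question}

The ratio between the upper and lower limits in Theorem \ref{thm:gap} can be as large as we like, but it is finite for each family. This is unavoidable with our construction, since consecutive powers of a fixed prime have bounded ratio. In particular, we have not ruled out that every finite family has a rational exponent. By contrast, the saturation numbers in \cite{Beh18} oscillate between different powers of $n$.

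\begin{question}\label{q:order}
Is there a finite family $\family$ of graphs such that $\ex(n,\family)$ is unbounded but is not $\Theta(n^{\alpha})$ for any $\alpha$? Can $\log\ex(n,\family)/\log n$ fail to converge?
\end{question}

A positive answer to Question \ref{q:order} along the present lines would need finitely many forbidden graphs that force a geometry whose possible orders are much sparser than the powers of a prime.

\end{document}
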